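# Convergence of the Critical Loop O(n) Interfaces to SLE for n = 2cos(π/m)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the loop $O(n)$ model on the hexagonal lattice at Nienhuis' critical point, for $n=2\cos(\pi/m)$ with $m\in\{4,5,\dots,\infty\}$. We prove that the Dobrushin interface converges to $\mathrm{SLE}_\kappa$ with $\kappa=4m/(m+1)$, and that alternating boundary conditions lead to hypergeometric SLE. The main step is to show that the Cauchy–Riemann relations missing from Smirnov's parafermionic observable hold asymptotically. This follows from reflection positivity, the sixfold symmetry of the lattice, and crossing estimates.

## 1 Introduction

The loop $O(n)$ model is a deformation of the domain walls of the Ising model. Nienhuis [Nie] predicted its critical point. Kager and Nienhuis [KN] and Smirnov [Smi] conjectured that the critical interface converges to $\mathrm{SLE}_\kappa$, where $n=-2\cos(4\pi/\kappa)$ and $\kappa\in[8/3,4]$. This is a theorem for $n=1$ [CS, CDHKS], and crossing estimates are known for $n\in[1,2]$ [DGPS]. Wu [Wu] showed how to pass from Dobrushin to alternating boundary conditions without a new observable. To our knowledge, the Dobrushin convergence needed there was open for every $n\ne1$. We prove it for infinitely many $n$.

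Throughout, $m\in\{4,5,\dots\}\cup\{\infty\}$ and
$$n=2\cos\frac\pi m,\qquad x=\frac1{\sqrt{2+\sqrt{2-n}}},\qquad \kappa=\frac{4m}{m+1},\qquad h=\frac{6-\kappa}{2\kappa}\in\Big[\frac14,\frac12\Big).$$
The values $n=\sqrt2$ and $n=\sqrt3$ correspond to the tricritical Ising and tricritical three-state Potts models. The value $n=2$ describes level lines of random Lipschitz functions.

We use the triangular lattice $\mathbb T=\mathbb Z+e^{i\pi/3}\mathbb Z$, with its *sites*, *triangles* and edge *midpoints*. A *discrete domain* is a union of triangles bounded by a simple closed curve. In a *configuration*, each triangle is empty or carries one arc, which joins two of its midpoints through its center. The arcs form disjoint loops, together with paths between prescribed *ends*. The weight is $x^{\#\text{arcs}}n^{\#\text{loops}}$.

Let $Z_\Omega$ be the total weight without ends, $Z_\Omega(a,b)$ the total weight with ends $a,b$, and $G_\Omega(a,b)=Z_\Omega(a,b)/Z_\Omega$. Discrete domains in $\delta\mathbb T$ *approximate* a marked Jordan domain if the boundary curves converge uniformly, together with the marked points. Curves are compared in the uniform metric modulo reparameterization.

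**Theorem 1.1.** *Let $(\Omega_\delta;a_\delta,b_\delta)$ approximate a bounded Jordan domain $(\Omega;a,b)$. The path from $a_\delta$ to $b_\delta$ converges weakly to $\mathrm{SLE}_\kappa$ in $\Omega$ from $a$ to $b$.*

**Theorem 1.2.** *Let discrete domains approximate a Jordan quad $(\Omega;a^L,a^R,b^R,b^L)$. Put ends at the four marked points, and condition on $a^L_\delta$ being joined to $b^L_\delta$. The two paths converge weakly to the unique pair $(\eta^L;\eta^R)$ in which each curve, given the other, is an $\mathrm{SLE}_\kappa$ in the remaining domain. The law of $\eta^L$ is the hypergeometric SLE $\mathrm{hSLE}_\kappa(0)$ of [Wu], with marked points $(a^R,b^R)$.*

Both results come from the scaling limit of the boundary two-point function. A *polygon* is a closed disc glued from finitely many planar polygons whose sides have lattice directions. We require its projection to $\mathbb C$ to be a local isometry in the interior, and its angles to be at most $2\pi$. It may overlap itself. We discretize it by moving each side to the nearest lattice line.

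**Theorem 1.3.** *Let $\Pi$ be a polygon, $a$ an interior point of a side, and $\varphi:\Pi\to\mathbb H$ a conformal map with $\varphi(a)=\infty$. The probability measure on boundary midpoints proportional to $G_{\Pi_\delta}(a_\delta,\cdot)$ converges weakly to the probability measure proportional to $|\varphi'(u)|^h|du|$.*

The parafermionic observable satisfies half of the discrete Cauchy–Riemann relations. The defect in the other half is a local quantity $X$ of spin $h-2$, and we bound it in two steps. First, reflection positivity and the rotation by $\pi/3$ force the full-plane two-point function of $X$ to decay at least like $r^{-2}$. This is a lattice form of the rule that a field of large spin has large dimension. Second, we transfer this bound to arbitrary boundary conditions. We cut the boundary into two pieces and move one piece around $X$, using polynomials in three transfer operators.

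The form $n=2\cos(\pi/m)$ is needed only for the positivity in Lemma 3.2. We do not treat the other values of $n$, nor the full loop ensemble.

**Outline and relation to previous work.** Section 2 derives mixing estimates from [DGPS]. Section 3 proves the full-plane bound. Sections 4, 5 and 6 prove Theorems 1.3, 1.1 and 1.2.

The observable is due to Smirnov [Smi]; see also [DS]. Its description as the endpoint of a topological line appears in [IWWZ, Fen]. Our Hilbert space is that of Osterwalder and Schrader [OS], and the second step above is modeled on the Reeh–Schlieder theorem [RS]. Reflection positivity has recently been used to obtain harmonicity or isotropy for local fields [DKLM, OA2, Qiu]. Conformal invariance has also recently been obtained for the square-lattice random-cluster model [ADHLM, OA1], where $\kappa\ge4$. We use none of these recent results. The martingale argument follows [Smi, KS], and Section 6 follows [Wu].

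## 2 Preliminaries

The mesh is $1$ unless stated otherwise. We write $\Lambda_r(w)$ for the lattice hexagon of radius $r$ around $w$, and $\Lambda_r=\Lambda_r(0)$. Radii are rounded to integers and exceed a large constant. Constants in $\lesssim$ and $\asymp$ do not depend on the scale.

A *hole* is a discrete domain whose triangles are removed, and in which disjoint curves, called *links*, are drawn between some boundary midpoints. Configurations must continue the links, and loops through links are counted. One link may stop at a point inside the hole, which then counts as an end. An end *at a site* $f$ means a sum over the six midpoints around $f$.

A *system* is a domain or polygon with some holes and with zero or two ends. Links may also be drawn outside its outer boundary. We write $\mathbb P$ for the normalized weights.

### 2.1 Spin representation

On a simply connected set without ends, a configuration is the set of domain walls of spins $\sigma=\pm$ on the sites, unique up to a global sign. On a triangulated disc or sphere, give $\sigma$ the weight $x^{e(\sigma)}n^{k(\sigma)}$, where $e$ counts disagreeing edges and $k$ counts clusters. If the boundary spins change sign at most twice, this is proportional to the loop weight.

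An *assignment* $\tau$ maps sites to $\{-,0,+\}$, where $0$ means free. Let $Z(\tau)$ be the total weight of the compatible spins.

**Lemma 2.1** ([DGPS]). *These weights satisfy the FKG lattice condition. Hence the measure conditioned on $\tau$ is positively associated and increasing in $\tau$, and*
$$Z(\tau)Z(\tau')\le Z(\tau\vee\tau')Z(\tau\wedge\tau').\tag{2.1}$$

*Proof.* We recall the argument, since we need general triangulations. Fix the spins off two sites $u,v$, and let $j$ be the number of plus clusters adjacent to both. The mixed second difference of the number of plus clusters is $j-\mathbf 1\{j>0\text{ or }u\sim v\}$. The same holds for minus clusters. Adjacent sites have a common neighbor, so the sum of the two differences is at least $-\mathbf 1\{u\sim v\}$. The lattice condition follows from $nx^2\le1$. Inequality (2.1) is the four functions theorem [AD]. ∎

If $\Omega'\subset\Omega$ share the boundary midpoints $a,b$, and $\gamma$ is the path from $a$ to $b$ in $\Omega$, then
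$$\mathbb P[\gamma\subset\Omega']\le G_{\Omega'}(a,b)/G_\Omega(a,b)\le1.\tag{2.2}$$
For the upper bound, shrink one boundary arc at a time and call it the plus arc. Apply (2.1) to the Dobrushin assignment of the smaller domain and the plus boundary assignment of the larger one. For the lower bound, note that $G_\Omega(a,b)$ is the sum over $\gamma$ of $x^{|\gamma|}$ times the probability, under plus boundary spins, that all triangles visited by $\gamma$ are plus. This probability increases when $\Omega$ shrinks.

Let $V$ be a hexagon with boundary spins $\xi$. Let $\pi$ be any pairing of the midpoints at which $\xi$ changes sign. Write $\mu^{\xi,\pi}$ for the spin measure in $V$ in which loops are counted after joining strands by $\pi$, and $\mu^\pm$ for constant boundary spins.

These measures describe any system locally, once its two ends are regarded as joined. Then $\pi$ may have crossings, and Lemma 2.1 does not apply. The next lemma replaces it.

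**Lemma 2.2.** *For every assignment $\tau$ of interior sites, $\mu^-(\cdot|\tau)\le\mu^{\xi,\pi}(\cdot|\tau)\le\mu^+(\cdot|\tau)$ stochastically.*

*Proof.* Let $\pi^-$ join the two ends of each plus arc of $\xi$. Then $\mu^{\xi,\pi^-}$ arises by joining $\partial V$ to one extra minus site. It is therefore positively associated and dominates $\mu^-$, also given $\tau$.

Let $\alpha(\sigma)$ be the pairing formed inside $V$, and let $\mathrm{cyc}$ count the cycles formed by two pairings. The density of $\mu^{\xi,\pi}$ with respect to $\mu^{\xi,\pi^-}$ is proportional to $n^{\mathrm{cyc}(\alpha,\pi)-\mathrm{cyc}(\alpha,\pi^-)}$.

The pairing $\alpha$ encodes the non-crossing partition of the plus arcs into clusters, and $\mathrm{cyc}(\alpha,\pi^-)$ is its number of blocks. Raising $\sigma$ coarsens the partition, which can be done by merging two blocks at a time. A merger reconnects two pairs of $\alpha$. It lowers $\mathrm{cyc}(\alpha,\pi^-)$ by one and $\mathrm{cyc}(\alpha,\pi)$ by at most one. So the density is increasing, which gives the first inequality. The second is symmetric. ∎

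More generally, let $Q\subset V$ be a set of triangles of a system, containing no end. Condition on the configuration off $Q$ and on the spins of $\partial Q$. The *wall* is the set of sites of the triangles of $V\setminus Q$. We call $Q$ a *plus window* if its sites in the wall are plus. The conditional law is then some $\mu^{\xi,\pi}$, conditioned on the whole wall being plus. Minus windows are defined likewise.

### 2.2 Crossing estimates

Our probabilistic input is the following result ([DGPS], Theorem 1 and property P5):
$$\mu^-_{\Lambda_{3r}}[\text{a plus circuit surrounds }\Lambda_r]\ge c>0.\tag{2.3}$$

**Lemma 2.3.** *Let $V=\Lambda_R$ and $r\le R/2$. Suppose $\tau$ has no minus site outside $\Lambda_r$. Under $\mu^{\xi,\pi}(\cdot|\tau)$, a plus circuit surrounds $\Lambda_r$ with probability at least $1-(r/R)^c$. If $E$ is the event that a given set of free sites of $\Lambda_r$ is plus, then*
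$$1-(r/R)^c\le\frac{\mu^{\xi,\pi}(E|\tau)}{\mu^+(E|\tau)}\le1.$$

*Proof.* By Lemma 2.2 it suffices to consider $\mu^-(\cdot|\tau)$. Given the spins outside a dyadic annulus, boundedly many circuits from (2.3) combine into a circuit of that annulus. By Lemma 2.1 this has probability bounded below, which gives the first claim. Given the outermost plus circuit, $E$ has probability at least $\mu^+(E|\tau)$, which gives the second. ∎

**Lemma 2.4.** *(i) Let $V=\Lambda_{2r}$, and let $\tau$ be plus on a connected, possibly empty, set and free elsewhere. Under $\mu^{\xi,\pi}(\cdot|\tau)$, the number of strands from $\partial V$ to $\partial V$ that meet $\Lambda_r$ has uniformly exponential tails.*

*(ii) Let $A$ be an annulus between two convex lattice polygons, of width at least $r$ and diameter at most $Kr$, with no hole or end in it. In any system, the number $J$ of strands crossing $A$ satisfies $\mathbb P[J\ge j]\le Ce^{-cj^2}$, with constants depending on $K$.*

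*Proof.* (i) The strands are the edges of a tree whose vertices are the clusters meeting $\partial V$. So it suffices to count those clusters that also meet $\Lambda_r$. Reveal the minus clusters meeting $\partial V$ one at a time. At each stage the unexplored triangles form a plus window. With probability at least $c$, a plus circuit then blocks all further minus clusters. Plus clusters are treated in the same way, after first revealing the cluster of the prescribed set.

(ii) Split $A$ into about $j/C_1$ concentric layers, where $C_1$ is large. They are many lattice spacings wide, since $J\lesssim r$. Cover the middle curves of the layers by $O(j^2/C_1^2)$ hexagons whose doubles stay in their layers. If $J\ge j$, the counts in (i) for these hexagons have sum $S\ge j^2/(2C_1)$. The hexagons fall into boundedly many families with disjoint doubles. By (i) and Hölder's inequality, $\mathbb E[e^{tS}]\le e^{Cj^2/C_1^2}$ for a fixed $t>0$. Apply Markov's inequality. ∎

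### 2.3 Partition functions

A *cut at scale $r$* is the boundary $\Gamma$ of a convex lattice polygon of inradius at least $r$ and diameter at most $Kr$. We also allow the three free sides of a half-hexagon of this size standing on a straight piece of boundary. The $r$-neighborhood of $\Gamma$ must contain no end, no hole and no other boundary. Constants may depend on $K$.

**Lemma 2.5.** *Let $O_1,O_2$ be two choices for the part of a system inside a cut, whose numbers of ends have the same parity. Let $O_1',O_2'$ be two choices for the outside. Then*
$$Z(O_1,O_1')\,Z(O_2,O_2')\asymp Z(O_1,O_2')\,Z(O_2,O_1').$$
*Suppose the cut is closed and the parity is even. Then the relative spin of two sites on opposite sides of its neighborhood, read along a fixed path, takes each value with probability at least $c$.*

*Proof.* In the even case, let $E$ be the event that $\Gamma$ has one prescribed spin. In the odd case, let $E$ be the event that $\Gamma$ is crossed only at $e_0$, the middle of its longest side. We claim that, given everything outside the neighborhood, $E$ has probability $\asymp p$, where $p$ depends only on $\Gamma$.

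Prescribe the spins of $\Gamma$ in boundedly many short pieces. In the odd case, begin with the two pieces next to $e_0$, which have opposite spins. Both lie in the inner half of one hexagon, so Lemma 2.3 applies to each in turn. Take the remaining pieces much shorter. Each is then centered in a hexagon where the spins already prescribed, including those of the boundary, agree with its own. The parity assumption ensures that this remains true when the cut closes up. By Lemma 2.3, each conditional probability is comparable to a number that depends only on $\Gamma$. This proves the claim.

On $E$ the weight factorizes. So $Z(O,O')\asymp Z_{\rm in}(O)Z_{\rm out}(O')/p$, which gives the first statement.

For the second, split $Z_{\rm in}=i_++i_-$ and $Z_{\rm out}=o_++o_-$ according to the spin of each site relative to $\Gamma$. The claim holds for either spin of $\Gamma$. Hence the two weights satisfy $pZ_+\asymp i_+o_+\asymp i_-o_-$ and $pZ_-\asymp i_+o_-\asymp i_-o_+$. It follows that $Z_+^2\asymp Z_-^2$. ∎

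For a bounded collection $O$ of holes and ends, set
$$[O]=\lim_{\Lambda\uparrow\mathbb C}Z_\Lambda(O)/Z_\Lambda.$$
The ratio is the expectation of a function of the pairing induced outside a fixed hexagon. The Gibbs measure is unique and has no infinite path [DGPS]. So the limit exists and is invariant under lattice symmetries. Lemma 2.5 has three consequences.

**(a)** If a cut separates $O$ from $O'$ and the parity is even, then $[OO']\asymp[O][O']$.

**(b)** Let $f,f'\in\Lambda_r(w)$, where $\Lambda_{4r}(w)$ meets no hole, boundary or other end. Moving an end from $f$ to $f'$ changes $Z$ by a bounded factor. Indeed, up to constants this factor does not depend on the outside, and the point reflection exchanging $f$ and $f'$ inverts it. Consequently there is a function $\mathsf A$ with
$$[ff']\asymp\mathsf A(|f-f'|)^2,\qquad \mathsf A(r')\asymp\mathsf A(r)\quad\text{for }r\le r'\le2r.$$

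**(c)** Suppose that within distance $10r$ of a boundary midpoint $u$ the system is a half-plane with no other end. Let $f$ be a site at height about $r$ above $u$. Moving an end from $f$ to $u$ multiplies $Z$ by a factor $\asymp\mathsf B(r)$, for a function $\mathsf B$ of $r$ alone.

## 3 Reflection Positivity

### 3.1 Phases

Consider a planar system whose two ends $o',o$ are sites or points in holes. If an end is a site $f$, the path stops at a midpoint $e$, and we prolong it by the segment $[e,f]$. Heading to $f$, it turns at $e$ by an angle $\varpi=\pm\pi/2$.

Let $c$ be a function on the six midpoints with $|c|\le1$. We write $X_c(f)$ for the end at $f$ weighted by $c(e)e^{ih\varpi}$, and $X(f)$ for the choice $c(e)=4(e-f)^2$.

The *twist* $\mathrm{tw}$ is the increment of $\arg\frac{z-o}{z-o'}$ along the path from $o'$ to $o$. It is symmetric in the two ends and invariant under rotations. The *phase* $\chi$ is $e^{-ih\,\mathrm{tw}}$ times the factors of the ends.

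An *exterior condition* on a discrete domain $D$ consists of an odd set of boundary midpoints, one of them distinguished and called $p_0$, and a non-crossing pairing of the others. If $D$ contains the end $X_c(f)$ and no other end or hole, the configuration outside $D$ induces an exterior condition. Here $p_0$ is the midpoint joined to the other end.

**Lemma 3.1.** *Given the configuration outside $D$, the phase is a constant times a function of the configuration in $D$, and this function depends only on the exterior condition. If the other end is on the boundary of a polygon, then $c(e)e^{-ihW}$ gives the same function. Here $W$ is the total turning of the path up to $e$.*

*Proof.* Take an exterior strand from $p$ to $p'$, and the arc of $\partial D$ from $p$ to $p'$ that avoids $p_0$. Together they do not separate $f$ from $o'$. So the strand may be replaced by the arc when computing the twist. After these replacements the path stays in $D$ beyond $p_0$, and $\arg(z-o')$ is single-valued on $D$. This proves the first claim.

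In a polygon, the strand and the arc bound a flat disc. So the turning of the strand depends only on $p,p',p_0$. We may therefore redraw the exterior in the plane, with $o'$ outside the convex hull of $D$ and of the paired strands. By Hopf's Umlaufsatz, $W+\varpi$ is the sum of the increments of $\arg(z-f)$ and $\arg(z-o')$. The second increment is now constant. ∎

Let $M_1(R)$ be the supremum of $|\mathbb E[\chi]|$ over exterior conditions on $\Lambda_R$, with the end $X(0)$. Let $M_0(R)$ be the same supremum over all ends $X_c(0)$. Both functions are non-increasing.

### 3.2 The Hilbert space

Let $\mathcal G_J=(n^{\mathrm{cyc}(\alpha,\beta)})$ be the Gram matrix of the non-crossing pairings of $J$ points.

**Lemma 3.2.** *$\mathcal G_J$ is positive semidefinite. Every $y$ in its range can be written as $y=\mathcal G_Jc$ with $\sum_\beta|c_\beta|\le(J+2)^{CJ}\max_\alpha|y_\alpha|$.*

*Proof.* Positivity for our values of $n$ is due to Jones [Jon]. Let $\mathcal V_J$ be the quotient Hilbert space, with Temperley–Lieb generators $e_i$. We claim that $\|v\|\le CJ^2\max_i\|e_iv\|$ for large $J$.

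For $m<\infty$, the Jones–Wenzl idempotent on $m-1$ strands acts as zero [Wen, KL]. It equals $1$ minus a fixed combination of nonempty words in the $e_i$, which gives the claim.

For $n=2$, the operators $1-e_i$ generate a unitary representation of the symmetric group. Every pairing joins some two neighbors, so it is negated by some $1-e_i$. Hence the group average vanishes. The claim follows because a permutation is a product of at most $J^2$ generators.

Now $\|e_iv\|$ is $\sqrt n$ times the norm of the vector of $\mathcal V_{J-2}$ obtained by joining the points $i$ and $i+1$. By induction, $\|v\|\le(J+2)^{CJ}\max_\alpha|(v,\alpha)|$. So the nonzero eigenvalues of $\mathcal G_J$ are at least $(J+2)^{-2CJ}$. As there are at most $2^J$ pairings, the lemma follows. ∎

An *object* is a bounded collection of holes, ends and spin factors. The *spin factor* at $z$ is $(-1)^k$, where $k$ counts the crossings of the leftward ray from $z$. Rays are tilted slightly to be in general position. Deforming the rays changes a product of an even number of spin factors by a deterministic sign.

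Suppose $O$ has zero or two ends and an even number of spin factors. Define $\langle O\rangle$ like $[O]$, with the phase and the spin factors inserted. The limit exists for the same reason, and $|\langle O\rangle|\le[O]$.

Let $\theta$ be the reflection in $\mathbb R$, which also conjugates the coefficients $c$. Consider objects above $\mathbb R$ with a fixed number of ends, zero or one, and a fixed parity of spin factors. Put
$$(O,O')=e^{-2ih(\mathrm{Arg}(o-o')-\pi/2)}\,\langle O\;\theta O'\rangle,$$
where $o,o'$ are the ends of $O$ and $\theta O'$. The prefactor is omitted if there are no ends.

**Lemma 3.3.** *This form is Hermitian and positive semidefinite. For lattice vectors $v$ with $\mathrm{Im}\,v\ge0$, the translations $S_v$ are commuting contractions of the resulting Hilbert space, and $S_v^*=S_{-\bar v}$. In particular $T=S_{i\sqrt3}$ satisfies $0\le T\le1$.*

*Proof.* We treat the case with ends, in a large hexagon centered at $0$. Draw the leftward rays from $o$ and $o'$, and join them outside the hexagon. Call the resulting curve the seam. Let $I$ be its algebraic intersection number with the path. Let $\vartheta,\vartheta'$ be the directions in which the path leaves $o,o'$, with branch cuts along the rays. Comparing the two arguments in the twist with these branches gives
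$$\mathrm{tw}+2\big(\mathrm{Arg}(o-o')-\pi/2\big)=\vartheta+\vartheta'+2\pi I.$$

Let the seam pass over everything, and take the Kauffman bracket [KL] with variable $q=ie^{i\pi/(2m)}$. The bracket replaces each crossing by its two smoothings, with coefficients $q$ and $q^{-1}$. A loop has value $-q^2-q^{-2}=n$, and a curl contributes $(-q^3)^{\pm1}=e^{\pm2\pi ih}$.

Since the seam lies on top, the diagram is an unlink of writhe $\pm I$. After replacing $q$ by $\bar q$ if necessary, its bracket is $n^{\#\text{loops}+1}e^{-2\pi ihI}$.

Now fix the points at which the diagram crosses $\mathbb R$, and resolve the crossings in each half separately. Summing over the upper configuration gives a linear combination of non-crossing pairings. Reflection exchanges the two smoothings and negates $\vartheta$ and $\varpi$, so the lower half has the conjugate coefficients. Thus the form is a sum of Gram forms, and Lemma 3.2 gives positivity. Without ends, the same argument works with no seam.

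Translation invariance gives the formula for adjoints. By Lemma 2.5 and (b), $(O,T^kO)$ grows at most polynomially in $k$. Iterating $\|Tu\|^2\le\|u\|\|T^2u\|$ gives $\|T\|\le1$. Finally, $S_v^*S_v$ is a power of $T$, and it equals $T$ when $v$ moves up by one row. ∎

The same construction applies to every lattice line.

### 3.3 Decay of the defect

**Proposition 3.4.** *If $f$ is at distance $r$ from the reflection line, then $\|X_c(f)\|\lesssim1$ and $\|X(f)\|\lesssim1/r$.*

*Proof.* The first bound holds because translations are contractions.

Let $v=X(e^{i\pi/3})$, $u=1+e^{i\pi/3}$ and $S=S_u$. Then $S$ is normal, $S^*S=T$ and $S^2=S_3T$. In $(S_3S^{k-2}v,v)$ the two ends differ by $ku$. In $(T^{k-1}v,v)$ they differ by $ki\sqrt3=e^{i\pi/3}ku$. The rotation by $\pi/3$ preserves the twist and multiplies each of the two coefficients by $e^{2\pi i/3}$. Including the prefactor, we obtain
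$$(S_3S^{k-2}v,v)=e^{i\phi}(T^{k-1}v,v),\qquad\phi=\tfrac{2\pi}3(h-2),\qquad\cos\phi\le-\tfrac{\sqrt3}2.$$

Let $\nu$ be the spectral measure of $S$ at $v$. For $k\ge3$ the identity reads
$$\int_{\lambda\ne0}\big(\lambda^k-e^{i\phi}|\lambda|^{2k}\big)|\lambda|^{-2}d\nu=0.$$
Multiply by $(k+1)t^k$ with $0<t<1$, sum over $k$, and take real parts. The region $|\lambda|<1/2$ contributes $O(1)$, and so do the missing terms $k\le2$ on its complement. Hence, uniformly in $t$,
$$\int_{|\lambda|\ge1/2}\left(\mathrm{Re}\frac1{(1-t\lambda)^2}-\frac{\cos\phi}{(1-t|\lambda|^2)^2}\right)\frac{d\nu}{|\lambda|^2}=O(1).$$

For $\mathrm{Re}\,w>0$ we have $\mathrm{Re}(w^{-2})\ge-\frac18(\mathrm{Re}\,w)^{-2}$. Also $1-t|\lambda|^2\le2(1-t|\lambda|)$. So the expression in parentheses is at least $\frac{\sqrt3-1}8(1-t|\lambda|)^{-2}$. Letting $t\uparrow1$ gives $\int(1-|\lambda|)^{-2}d\nu<\infty$. Therefore $\|S^kv\|^2=\int|\lambda|^{2k}d\nu\lesssim k^{-2}$. ∎

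## 4 Parafermionic Observable and Proof of Theorem 1.3

### 4.1 Arbitrary boundary conditions

**Proposition 4.1.** *For $j=0,1$ we have $M_j(R)\lesssim R^{-j}/\mathsf A(R)$.*

*Proof.* Write $M=M_j$ and $\Theta(R)=R^{-j}/\mathsf A(R)$. In this proof, $X$ denotes the relevant end at $0$. We shall show that for every $\varepsilon>0$ there is $\eta_0\in(0,1)$ such that, for every $\varepsilon'>0$ and all large $R$,
$$M(8R)\le C\varepsilon M(R)+\varepsilon'M(\eta_0R)+C(\varepsilon,\varepsilon')\,\Theta(R).\tag{4.1}$$
The first constant does not depend on $\varepsilon$.

This suffices. Since $\Theta(2R)\asymp\Theta(R)$, we can choose $\varepsilon$ and then $\varepsilon'$ so that $M(R)/\Theta(R)\le\frac12\sup_{r\le R/2}M(r)/\Theta(r)+C$ for large $R$. Then $M/\Theta$ is bounded.

We use the following observation twice. Suppose $\Lambda_t(w)$ is disjoint from $\Lambda_R$, and the triangles of the system in it form a plus or minus window. Let $E$ be the event that $\Lambda_s(w)$ is monochromatic. Assume the wall is empty or meets $\Lambda_s(w)$. Then
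$$|\mathbb E[\chi]-\mathbb E[\chi|E]|\le C(s/t)^cM(R).\tag{4.2}$$
To see this, let $\Phi$ be the conditional expectation of $\chi$ given the outside of $\Lambda_R$, so that $|\Phi|\le M(R)$. By Lemma 2.3, conditioning on $E$ changes the law outside $\Lambda_{\sqrt{st}}(w)$ by a factor $1+O((s/t)^c)$. With probability $1-O((s/t)^c)$, a monochromatic circuit in $\Lambda_t(w)$ surrounds $\Lambda_{\sqrt{st}}(w)$. On that event $\Phi$ does not depend on the inside of the circuit. This proves (4.2).

*Step 1: simplifying the exterior condition.* Start from any exterior condition on $\Lambda_{8R}$. Condition the two hexagons $\Lambda_{\eta R}(\pm4R)$ to be monochromatic. By (4.2), for small $\eta=\eta(\varepsilon)$ this changes $\mathbb E[\chi]$ by at most $\varepsilon M(R)$.

Let $D$ be $\Lambda_{4R}$ with these two hexagons removed. Its boundary consists of an upper arc, a lower arc and two notches. The configuration outside $D$ induces an exterior condition with no marked point on the notches.

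A strand joining the upper arc to the lower arc has diameter at least $\eta R$. Cover $\partial D$ by hexagons of radius $\eta R/10$ and apply Lemma 2.4(i). With probability at least $1-\varepsilon$ there are at most $K=K(\varepsilon)$ such strands.

Up to an error $C\varepsilon M(R)$, it therefore suffices to bound $|\mathbb E^\zeta[\chi]|$ for an exterior condition $\zeta$ on $D$ with at most $K$ such pairs. By reflection, we assume that $p_0$ is on the lower arc.

*Step 2: cutting the boundary in two.* Let $\rho\approx\eta'R$ be a multiple of $\sqrt3$, where $\eta'$ is small. Define two holes in the plane by
$$U=(\Lambda_{5R}\setminus D)\cap\{\mathrm{Im}\,z\ge\rho\},\qquad L=(\Lambda_{5R}\setminus D)\cap\{\mathrm{Im}\,z\le-\rho\}.$$
They are separated by a left and a right corridor.

Draw the pairs of $\zeta$ as disjoint links in $\Lambda_{5R}\setminus D$ that avoid the left corridor. Join $p_0$ by a short link to an end in $L$. The $k\le K$ links between the two arcs cross the right corridor vertically, at abscissas $4R+iR/(K+1)$ for $1\le i\le k$. Erase their parts in the corridor. This defines a system $ULX$, which we place in a hexagon of radius tending to infinity.

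Let $E_0$ be the event that $\partial U$ and $\partial L$ have the same spin across the right corridor, near its entrance from $D$. By parity, on $E_0$ they have the same spin across both corridors, away from the marked points.

Given $E_0$, condition on $k+2$ monochromatic hexagons of radius $4\rho$ that block the corridors. Put one in the tip of each notch, and one at each abscissa $4R+(i+\frac12)R/(K+1)$. Each pair of facing marked points is now alone in its cell, so the erased links are restored. The law in $D$ becomes $\mathbb P^\zeta$, and the phases agree by Lemma 3.1.

Each blocking hexagon is centered in a window of radius $c\min(\eta,1/K)R$. By (4.2), for small $\eta'=\eta'(\varepsilon)$,
$$|\mathbb E^\zeta[\chi]|\le\varepsilon M(R)+|\mathbb E^{ULX}[\chi|E_0]|.$$

From now on, constants may depend on $\varepsilon$. Lemma 2.5, with a cut around $U$, gives $\mathbb P[E_0]\gtrsim1$. Moreover $\mathbf 1_{E_0}=(1+\sigma_z\sigma_{z'})/2$ for two sites $z\in\partial U$ and $z'\in\partial L$. Put $Y=LX$ and $M'=M(\rho/20)$. To prove (4.1), it remains to show that for every $\varepsilon'>0$,
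$$\frac{|\langle UY\rangle|}{[U][Y]}\le\varepsilon'M'+C(\varepsilon')\Theta(R).\tag{4.3}$$
Here $U$ and $L$ carry either no spin factor or one each, and we have used $[UY]\asymp[U][Y]$.

*Step 3: replacing $Y$ by objects without ends.* Push the sides of the trapezoid $\Lambda_{5R}\cap\{\mathrm{Im}\,z\le0\}$ outwards by $\rho/10$ and by $\rho/5$. Let $A$ be the annulus between the two resulting trapezoids.

Fix a configuration $\omega_A$ in $A$, with $J$ crossing strands. Close these strands outside $A$ by a non-crossing pairing $\alpha$. Let $z_\alpha$ be the total weight of $\omega_A$ and of the configurations it surrounds. Let $y_\alpha$ be the same sum with the phase inserted, together with the part of the spin factor read up to the outer boundary of $A$. Conditioning outside $\Lambda_{\rho/20}$ gives
$$|y_\alpha|\le M'z_\alpha\le M'n^J\min_{\alpha'}z_{\alpha'}.$$

Join the two ends by a seam in the region surrounded by $A$, and expand the bracket as in Lemma 3.3. This shows that $y$ is in the range of $\mathcal G_J$. Write $y=\mathcal G_Jc$ as in Lemma 3.2.

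Let $O(\omega_A,\beta)$ be the hole bounded by the outer boundary of $A$. Its links are the strands of $\omega_A$ that meet this boundary, closed on the inside by $\beta$. It carries the remaining part of the spin factor, if there is one. Set
$$\tilde Y=\sum_{\omega_A,\beta}c_\beta\,O(\omega_A,\beta).$$
Then $\langle O'Y\rangle=\langle O'\tilde Y\rangle$ for every object $O'$ without ends lying outside $A$. By Lemma 2.4(ii),
$$\sum_{\omega_A,\beta}|c_\beta|\,[O(\omega_A,\beta)]\le M'\,[Y]\;\mathbb E^Y\big[n^{2J}(J+2)^{CJ}\big]\lesssim M'[Y].$$

By (a), a hole $O$ without ends, of diameter $O(R)$ and at distance at least $\rho/10$ from a lattice line, has norm $\|O\|\lesssim[O]$ for that line. Hence $\|\tilde Y\|\lesssim M'[Y]$ for every lattice line at distance at least $\rho/4$ from $A$.

*Step 4: moving $U$.* For a lattice vector $v$, put
$$\Psi(v)=|\langle(U+v)Y\rangle|/([U][Y]).$$
Suppose a lattice line separates $U+v$ from $A$, at distance at least $\rho/4$ from both. Let $\mathbf n$ be its unit normal towards $U+v$. Let $t=\lfloor\rho/20\rfloor$ and $U_0=U+v-\sqrt3\,t\,\mathbf n$. In the Hilbert space of this line, $U+v=T^tU_0$ and $\|U_0\|\lesssim[U]$.

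Fix $N$ and $\varepsilon_1>0$. By Weierstrass' theorem, some polynomial $p(\lambda)=\sum_{l=N}^{N'}p_l\lambda^{l+1}$ is within $\varepsilon_1$ of $\lambda$ on $[0,1]$. Then $\|T^tU_0-p(T^t)U_0\|\le\varepsilon_1\|U_0\|$. Pairing with the mirror image of $\tilde Y$ gives
$$\Psi(v)\le C\varepsilon_1M'+C(N,\varepsilon_1)\max_{N\le l\le N'}\Psi(v+l\sqrt3\,t\,\mathbf n).\tag{4.4}$$

Apply (4.4) at $v=0$ with $\mathbf n=i$. If $N$ is large, all the resulting translates can be separated from $A$ by a line with normal $e^{i\pi/6}$. Apply (4.4) to them in that direction, with a much larger $N$. The new translates can be separated from $A$ by a line with normal $e^{-i\pi/6}$. Apply (4.4) a third time, with $N$ so large that all final vectors satisfy $\mathrm{Im}\,v\le-100R$.

At each stage, choose $\varepsilon_1$ small compared with the constants of the earlier stages. None of these choices depends on $R$. We obtain
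$$\Psi(0)\le\varepsilon'M'+C(\varepsilon')\sup_{\mathrm{Im}\,v\le-100R}\Psi(v).$$

*Step 5: the half-plane bound.* For such $v$, the line $\mathrm{Im}\,z=-\rho/2$ separates $X$ from both holes. Let $\theta$ be the reflection in this line. The Cauchy–Schwarz inequality, Proposition 3.4 and (a) give
$$|\langle(U+v)LX\rangle|\le\|X\|\,\|(U+v)L\|\lesssim\rho^{-j}\,[U]\,[L\,\theta L]^{1/2}.$$
Apply Lemma 2.5 to a cut that has one side on this line and surrounds $\theta L$ and $0$. It gives
$$[L\,\theta L]\,[X\,\theta X]\asymp[LX]\,[\theta L\,\theta X]=[Y]^2.$$
Since $[X\,\theta X]\asymp\mathsf A(\rho)^2$, we conclude that $\Psi(v)\lesssim\Theta(\rho)\lesssim\Theta(R)$. This proves (4.3). ∎

### 4.2 The observable

In a discretized polygon with boundary midpoint $a$, define
$$F(e)=\frac1Z\sum_{\omega:\,a\to e}e^{-ihW}x^{\#\text{arcs}}n^{\#\text{loops}},\qquad F(a)=G(a,a)=1.$$
Smirnov's relation ([Smi]; see [DS] and [DGPS, Section 4]) states that, for every triangle with center $v$,
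$$\sum_e(e-v)F(e)=0,\tag{4.5}$$
where $e$ runs over its three midpoints. Its proof uses only that a simple loop turns by $\pm2\pi$ and does not surround $a$. So it holds in polygons. At a boundary midpoint $u$ the turning $W(u)$ is deterministic, and $|F(u)|=G(a,u)$.

**Lemma 4.2.** $\mathsf A(r)\mathsf B(r)\gtrsim r^{-1/2}$.

*Proof.* Let $\Delta$ be an equilateral triangle of side $R=Cr$, with $a$ in the middle of its base. Summing (4.5) gives
$$\sum_{u\ne a}\cos\big((1-h)W(u)\big)\,G_\Delta(a,u)=1.$$
On the base $W=\pm\pi$, so the cosine is negative. Hence $G_\Delta(a,u)\ge1/(2R)$ for some $u$ on another side.

Enlarge $\Delta$ to a polygon $\Delta'$ of fixed shape. Its boundary should contain the middle third of the base, and the side of $u$ prolonged in both directions. By (2.2), $G_{\Delta'}(a,u)\ge1/(2R)$. Move both ends into the bulk by (c), bring them to the center by (b), and surround them by a cut. This gives $G_{\Delta'}(a,u)\asymp\mathsf B(r)^2\mathsf A(r)^2$. ∎

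For a site $f$, let $\mathcal X(f)=\sum_e(e-f)^2F(e)$, summed over the interior midpoints around $f$. Let $\mathcal M=\sum_uG(a,u)$, summed over all boundary midpoints including $a$. We continue to use lattice units, so $\Pi_\delta$ has size of order $1/\delta$.

**Lemma 4.3.** *In $\Pi_\delta$ we have $\sum_f|\mathcal X(f)|\lesssim\delta^{-1/2}\mathcal M$ and $\sum_e|F(e)|\lesssim\delta^{-3/2}\mathcal M$.*

*Proof.* Let $f$ be at distance $d$ from the boundary, with $d$ large. Within distance $Cd$ of $f$ there are at least $cd$ boundary midpoints $u$ that lie at distance at least $cd$ from $a$ and from the corners. A bounded number of moves (b), followed by (c), gives $G(a,f)\asymp G(a,u)/\mathsf B(c'd)$.

By Lemma 3.1, Proposition 4.1 and Lemma 4.2,
$$|\mathcal X(f)|\le M_1(d/2)\,G(a,f)\lesssim d^{-1/2}G(a,u).$$
In the same way, $M_0$ gives $|F(e)|\lesssim d^{1/2}G(a,u)$ for the midpoints around $f$. For bounded $d$, both quantities are $\lesssim G(a,u)$ for a nearest $u$. Indeed, adding one arc modulo $2$ moves an end and changes the weight by a bounded factor.

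Average over $u$ and sum over $f$. At each dyadic scale $d\lesssim1/\delta$, a given $u$ is used by $O(d^2)$ sites, each with weight $O(1/d)$. The lemma follows. ∎

### 4.3 Proof of Theorem 1.3

Let $g$ be holomorphic in $\Pi_\delta$, with $k$-th derivative $O(\delta^k)$ for $k\le3$. Multiply (4.5) by $g(v)$ and sum over $v$. For an interior midpoint $e$ between the centers $v,v'$ and the sites $f,f'$,
$$(e-v)\big(g(v)-g(v')\big)=\tfrac13(e-f)^2\big(g'(f)+g'(f')\big)+O(\delta^3).$$
So the interior midpoints contribute $\frac13\sum_fg'(f)\mathcal X(f)+O(\delta^3\sum_e|F(e)|)$. By Lemma 4.3,
$$\frac1{\mathcal M}\Big(\sum_{u\ne a}g(u)\,e^{i(1-h)W(u)}G(a,u)-g(a)\Big)=O(\delta^{1/2}).\tag{4.6}$$

Let $\psi$ map the unit disc conformally onto $\Pi$, with $\psi(1)=a$. Let $\psi_\delta$ be corresponding maps for $\Pi_\delta$, which converge to $\psi$ after rescaling. Pull back to the circle both the probability measure $G(a,\cdot)/\mathcal M$ and the complex measure in (4.6). Let $\nu$ and $\lambda$ be joint subsequential limits.

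Take $g=p\circ\psi_\delta^{-1}$, where $p'$ is a fixed polynomial times $\prod_k(\zeta-\zeta_k)^6$, and the $\zeta_k$ are the preimages of the corners. Since all angles are at most $2\pi$, the derivative bounds hold. The limiting polynomials, together with the constants, are dense in the disc algebra. This is because no nonzero combination of derivatives at boundary points is bounded in the supremum norm. So $\lambda$ annihilates the disc algebra. By the F. and M. Riesz theorem, $d\lambda=H(\zeta)d\zeta$ with $H$ in the Hardy space $H^1$.

Next, $\nu$ has no atom at a corner or at $a$. At a corner, the phases of the two sides differ by at most $(1-h)\pi<\pi$. Near $a$, the phases are $-1$ and $e^{\pm i(1-h)\pi}$, which have negative real part because $h<1/2$. In both cases an atom of $\nu$ would give an atom of $\lambda$. Therefore $d\lambda=e^{i(1-h)W}d\nu$.

Set $H_0=(\psi')^{1-h}(1-\zeta)^{-2h}$. Along the circle, $W$ differs from $\arg(\psi'd\zeta)$ by a constant, and $d\zeta/(1-\zeta)^2$ has constant argument. So $H/H_0$ has constant argument almost everywhere.

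The function $1/H_0$ has only power singularities, of order at most $1-h$. So it lies in $H^1$, and $H/H_0\in H^{1/2}$. A function in $H^{1/2}$ with nonnegative boundary values is constant [NN]. Hence $d\nu\propto|H_0||d\zeta|$, which is proportional to the pullback of $|\varphi'|^h|du|$. ∎

## 5 Proof of Theorem 1.1

We now use the lattice $\delta\mathbb T$. The interface has plus spins on its left and minus spins on its right. An initial piece of it corresponds to an assignment, namely the spins of the triangles it has visited.

### 5.1 Tightness

We use the criterion of [KS, Theorem 1.5 and Corollary 1.7]. Given the curve up to a stopping time, a crossing of an annulus is *unforced* if it lies in a component of the annulus, within the slit domain, that does not separate the tip from the target. Suppose unforced crossings of annuli of large modulus have conditional probability at most $1/2$. Then the uniformized curves and their driving functions are tight. Every limit is a Loewner curve with strictly increasing capacity, driven by the limit of the driving functions.

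A component that does not separate touches the wall of only one sign. Let $Q^+$ be the union of those with a plus wall. A crossing of $Q^+$ by the interface gives a minus crossing of $Q^+$.

Condition on the spins outside a dyadic subannulus, and cover its middle circle by boundedly many small hexagons. Each meets $Q^+$ in a plus window. By Lemma 2.3 and positive association, all minus crossings of $Q^+$ are blocked in this subannulus with probability at least $c$. Using many subannuli, and then exchanging the signs, verifies the criterion. By Radó's theorem the uniformizing maps converge uniformly, so the curves themselves are tight.

### 5.2 Slit domains

Let $\Omega$ be a planar polygon, with $a,b$ interior points of sides. Let $\mathsf H\subset\overline\Omega$ be a small half-hexagon centered at $b$, with base $I'$. Let $I$ be the middle half of $I'$.

Let $\gamma_\delta$ be initial pieces of interfaces, with assignments $\tau$, that stay a fixed distance from $\mathsf H$. Suppose they converge uniformly. Suppose also that the slit domains, marked at their tips, converge in the Carathéodory sense to $(D,p)$. Let $\varphi_D:D\to\mathbb H$ send $p$ to $\infty$.

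For $u\in I$, let $Z(\tau,u)$ be the partition function in which the boundary spins change sign at $u$. Order $I$ so that increasing $u$ adds plus spins. By (2.1),
$$\tau\le\tau'\quad\Longrightarrow\quad Z(\tau',u)/Z(\tau,u)\text{ is non-decreasing in }u.\tag{5.1}$$
In particular, the probability measure $\nu_\tau\propto Z(\tau,\cdot)$ on $I$ is stochastically increasing in $\tau$.

**Proposition 5.1.** *$\nu_\tau$ converges weakly to the probability measure $\nu_D\propto|\varphi_D'(u)|^h|du|$ on $I$.*

*Proof.* We show that every subsequential limit is dominated by $\nu_D$. Exchanging the signs gives the reverse bound. The idea is to push the plus wall inwards and the minus wall outwards until the domain is a polygon.

*The polygon.* The boundary of $D$ is locally connected. So a conformal map $\psi$ from the disc onto $D$ is continuous up to the circle. Fix $\varepsilon>0$. On the preimage of the minus arc from $p$ to $I'$, choose points $\zeta_1,\dots,\zeta_N$ in this order. Choose them so that they cut it into arcs which, as well as their images, have diameter less than $\varepsilon$.

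Consider the part of the slit domain within distance $t$ of $\psi(\zeta_i)$, and its component at $\zeta_i$. By Beurling's estimate, for small $t$ and small $\delta$ these components are disjoint minus windows. Choose $s$ so small that $N(s/t)^c<\varepsilon$.

Take a planar polygon $P\subset D\cup I'$ with $I'$ as a side, whose remaining boundary is very close to the circle in the coordinate $\psi^{-1}$. Let $q_i$ be the last point of $P$ on the image of the radius to $\zeta_i$. We may assume that $q_i$ is not a corner.

Let $K_i$ consist of a short segment of $\partial P$ around $q_i$ and a lattice path from it to the wall. This path runs outside $P$ and follows the radius until it is close to the wall. If $P$ is large enough, $K_i$ lies in the $i$-th window, within distance $s$ of $\psi(\zeta_i)$. Let $c_i$ be the arc of $\partial P$ between $K_i$ and $K_{i+1}$, where $c_N$ ends at $I'$. These arcs have diameter $O(\varepsilon)$.

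Glue to $P$, along each $c_i$, a separate copy of $\Omega\setminus P$. The result is a polygon $\Pi$. Mark it at the endpoint $p'$ of $K_1\cap\partial P$ that is not on $c_1$.

*Comparison.* We change the assignment in three moves.

1. Make all the $K_i$ minus. By Lemma 2.3, this multiplies $Z(\tau,u)$ by $1+O(\varepsilon)$ times a number independent of $u$. The $K_i$ divide the slit domain outside $P$ into a part containing the tip and parts $P_i$ attached along the $c_i$.
2. Make the free sites of the part containing the tip plus, including those on $\partial P$. This raises the assignment. What remains is the Dobrushin domain $P\cup\bigcup_iP_i$, with ends $p'$ and $u$.
3. This domain is obtained from $\Pi_\delta$ by making the $i$-th copy minus outside $P_i$. Free these sites, which raises the assignment again.

By (5.1) and Theorem 1.3, every limit of $\nu_\tau$ is dominated, up to $O(\varepsilon)$, by the measure on $I$ proportional to $|\varphi_\Pi'|^h|du|$. Here $\varphi_\Pi(p')=\infty$.

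*The limit $\varepsilon\to0$.* Start a Brownian motion at a fixed point of $D$ and lift it to $\Pi$. In the coordinate $\psi^{-1}$, its hitting point on $\partial P$ converges to its exit point from $D$. It is absorbed there unless it hits some $c_i$. We claim that in this case, with probability tending to one, it is absorbed on the minus arc of $\partial\Pi$ between $p'$ and $I'$.

Suppose it reaches distance $\sqrt\varepsilon$ from the gluing arc inside some copy. By Beurling's estimate, it is then absorbed in that copy with high probability. Until that time, retracting each copy onto its gluing arc gives a path in $P$ within $2\sqrt\varepsilon$ of the planar motion.

With high probability, before moving a distance $o(1)$, the planar motion closes a loop around its exit point from $D$, in a way that is stable under perturbations of size $2\sqrt\varepsilon$. A path in $P$ cannot do this. So absorption occurs earlier. The retracted path then has small diameter, also in the coordinate $\psi^{-1}$. This proves the claim.

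Thus the harmonic measures in $\Pi$ of the arcs between $p'$ and points of $I'$ converge to the corresponding ones in $D$. Hence $\varphi_\Pi\to\varphi_D$ locally uniformly, after normalization. By Schwarz reflection, the derivatives converge on $I$. ∎

Let $r(u)=Z(\tau,u)/Z(\emptyset,u)$, where $\emptyset$ is the assignment before any exploration. This is the probability that the interface from $a$ to $u$ begins with $\gamma_\delta$.

**Corollary 5.2.** *For $u$ in the interior of $I$, the ratio $r(u)/r(b)$ is bounded uniformly in $\gamma_\delta$ and small $\delta$, and*
$$\frac{r(u)}{r(b)}\longrightarrow\left|\frac{\varphi_D'(u)\,\varphi_\Omega'(b)}{\varphi_D'(b)\,\varphi_\Omega'(u)}\right|^h,\qquad\text{where }\varphi_\Omega(a)=\infty.$$

*Proof.* Let $\tau^-$ make everything outside the interior of $\mathsf H$ minus, except for a plus segment of $I'$ that ends at $u$ and starts just outside $I$. Define $\tau^+$ symmetrically. Then $\tau^-\le\tau\le\tau^+$, and Theorem 1.3 applies to $\tau^\pm$.

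By (5.1), the density of $\nu_\tau$ with respect to $\nu_{\tau^\pm}$ is monotone. Both measures converge weakly to measures with positive continuous densities. So this monotone density converges locally uniformly in the interior of $I$. The same holds for $\emptyset$, and dividing gives the limit. Finally, $Z(\tau,u)/Z(\tau,b)$ lies between its values for $\tau^-$ and $\tau^+$, which gives the bound. ∎

### 5.3 Identification

*Proof of Theorem 1.1.* First let $\Omega$ be a planar polygon as above. Map $(\Omega;a,b)$ to $(\mathbb H;0,\infty)$ and take a subsequential limit, with driving function $W_t$ and Loewner maps $g_t$. Stop when $t$ or $|W_t|$ reaches a generic constant. Choose $\mathsf H$ so small that the stopped curves stay away from it.

The ratio $r(u)/r(b)$ is the Radon–Nikodym derivative of the interface aimed at $u$ with respect to the interface aimed at $b$. It is therefore a martingale of the exploration. By Corollary 5.2 and bounded convergence, for every large $y$ the stopped process
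$$\left(\frac{y^2g_t'(y)}{(g_t(y)-W_t)^2}\right)^h=1+\frac{2hW_t}y+\frac{h(2h+1)W_t^2-6ht}{y^2}+O(y^{-3})$$
is a martingale. Since $2h+1=6/\kappa$, both $W_t$ and $W_t^2-\kappa t$ are local martingales. By Lévy's theorem, the limit is $\mathrm{SLE}_\kappa$.

Now let $\Omega$ be a Jordan domain. Join $a$ and $b$ by disjoint exterior arcs to the boundary of a large hexagon. These arcs split the exterior into a plus region and a minus region. Doing the same for $\Omega_\delta$ defines an assignment $\tau$ on the hexagon.

Enlarge the plus region slightly and shrink the minus region slightly, making both polygonal. The complement is a marked polygon $\Omega^+$. By the Schoenflies theorem, its boundary can be taken uniformly close to $\partial\Omega$. Define $\Omega^-$ symmetrically. For small $\delta$, the assignment $\tau$ lies between those of $\Omega^-$ and $\Omega^+$. By Lemma 2.1 the three interfaces, prolonged by the exterior arcs, can be coupled so that they are ordered.

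Let $\delta\to0$ and then $\Omega^\pm\to\Omega$. The two outer curves converge to ordered simple curves with the same law, that of the prolonged $\mathrm{SLE}_\kappa$ in $\Omega$. So they coincide, and every limit of the middle curve runs along this simple curve. Its capacity is strictly increasing by Section 5.1, so it does not backtrack. ∎

## 6 Proof of Theorem 1.2

We use [Wu, Theorem 1.2], whose uniqueness part is [MS, Theorem 4.1]. For $\kappa\le4$, consider ordered pairs of curves in a quad, each avoiding the opposite side. There is a unique law on such pairs under which each curve, given the other, is $\mathrm{SLE}_\kappa$ in the remaining domain. Its left marginal is $\mathrm{hSLE}_\kappa(0)$.

Given a path $\eta$ from $a^L_\delta$ to $b^L_\delta$, let $\Omega^\eta_\delta$ be the component of the unvisited triangles that contains $a^R_\delta$ and $b^R_\delta$. With respect to the Dobrushin interface, $\eta^L_\delta$ has density proportional to
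$$G_{\Omega^\eta_\delta}(a^R_\delta,b^R_\delta)\big/G_{\Omega_\delta}(a^R_\delta,b^R_\delta),$$
read as zero if there is no such component.

By (2.2), this ratio is at most $1$. Also by (2.2), its mean is at least the probability that two independent Dobrushin interfaces are disjoint. By Theorem 1.1, that probability is bounded below. Hence the densities are uniformly bounded.

It follows that $\eta^L_\delta$ is tight and that its limits are absolutely continuous with respect to $\mathrm{SLE}_\kappa$. In particular, they are simple and meet the boundary only at their endpoints. The same holds for $\eta^R_\delta$.

Take a joint subsequential limit $(\eta^L;\eta^R)$, and couple so that the convergence is almost sure. The domains $\Omega_\delta^{\eta^L_\delta}$ then approximate the Jordan domain to the right of $\eta^L$. By Theorem 1.1, the conditional law of $\eta^R$ given $\eta^L$ is $\mathrm{SLE}_\kappa$ in that domain. The symmetric statement also holds, and the characterization above identifies the limit. ∎
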